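\documentclass[reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{mathtools,amssymb,amsthm,booktabs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\Sp}{{\mathrm{Sp}}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Anderson localization on continuum strips]{Center Cocycles, Holonomies, and Anderson Localization at All Energies on Continuum Strips}
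\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Anderson model on a two-dimensional continuum strip is localized on its whole spectrum. The result holds for every width, every disorder strength and every non-degenerate bounded single-site distribution, including the Bernoulli distribution. Away from a discrete set of energies we also obtain exponential dynamical localization in expectation. This answers a question raised by Boumaza and Stolz.

The strip has infinitely many coupled channels and no transfer matrix. Adapting the center-bundle method of Li, Wang, You and Zhou for long-range operators, we reduce the eigenvalue equation to a symplectic cocycle of finite rank. This cocycle depends on the entire random sequence, but it has exact stable and unstable holonomies. We verify a twisting property of the holonomies far below the spectrum and continue it analytically in the energy. Twisting excludes zero Lyapunov exponents and yields large deviation estimates, from which localization follows.
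\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

In one dimension, Anderson localization is usually proved through products of random matrices \cite{GMP,CKM,DSS,KLS}. One writes the eigenvalue equation as a finite-dimensional cocycle, shows that its Lyapunov exponents do not vanish, and converts this into decay of eigenfunctions. A wire of finite thickness should behave in the same way, since waves can escape along one axis only. Its eigenvalue equation, however, is an elliptic partial differential equation. The Cauchy problem is ill posed, infinitely many transverse modes are coupled, and the first step of the scheme is missing.

Let $Y\subset\R^d$ be a bounded connected open set. On $L^2(\R\times Y)$, with Dirichlet boundary conditions, consider
\begin{equation}\label{eq:H}
H_\omega=-\Delta+V_\omega,\qquad
V_\omega(x,y)=V_{\rm per}(x,y)+\sum_{n\in\Z}\sum_{i=1}^r\omega_{n,i}\,f_i(x-n,y).
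\end{equation}
Here $V_{\rm per}$ and $f_1,\dots,f_r$ are bounded, real and measurable, $V_{\rm per}$ is $1$-periodic in $x$, and the $f_i$ vanish for large $|x|$. The vectors $\omega_n\in\R^r$ are independent, with a common law $\varrho$ whose support $S$ is compact. We write $\Omega=S^\Z$, $\PP=\varrho^{\Z}$ and $(T\omega)_n=\omega_{n+1}$. Throughout the paper we assume:
\begin{itemize}
\item[(H1)] there are $a,b\in S$ such that $F:=\sum_i(b_i-a_i)f_i$ is nonnegative and is not zero almost everywhere.
\end{itemize}
This holds if the $f_i$ are nonnegative and not all zero, and the $\omega_{n,i}$ are i.i.d.\ and non-constant. When $Y$ is an interval, \eqref{eq:H} is the Anderson model on a \emph{continuum strip}. It includes the restriction of the planar Anderson--Bernoulli model to a strip of any width. Our aim is to prove localization for this operator at all energies (Theorem~\ref{thm:strip}).

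The lack of a transfer matrix also occurs in a different subject, the Aubry duals of analytic quasi-periodic operators, which have infinite range. Ge and Jitomirskaya \cite{GJ} attached a finite-dimensional center dynamics to these duals by finite-range approximation. Li, Wang, You and Zhou \cite{LWYZ} then gave a direct construction for analytic hopping and small potentials over an arbitrary base. They invert the operator-valued symbol on two circles, and obtain a trivial bundle of finite rank inside an exponentially weighted space of solutions. We carry this construction over to \eqref{eq:H}. On a strip the potential need not be small, because large gaps between transverse eigenvalues take the place of smallness.

\subsection{The center bundle of a waveguide}

Let $H_\perp$ be the Dirichlet Laplacian on $Y$. Denote its eigenvalues by $0<\mu_1\le\mu_2\le\cdots$, and fix a real orthonormal eigenbasis $(\phi_j)$. Put $u_j(x)=\int_Yu(x,y)\phi_j(y)\,dy$ and $B=\sup_\omega\|V_\omega\|_\infty$.

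\begin{definition}
An integer $m\ge1$ is \emph{admissible} if $\mu_{m+1}-\mu_m>4B$. For such $m$ we set $\mu_*=(\mu_m+\mu_{m+1})/2$, and for $E<\mu_*/2$ we set $\eta=\sqrt{\mu_*-E}$ and
\[
\X=\{u:e^{-\eta|x|}u\in L^2(\R\times Y)\},\qquad
\X_\pm=\{u:e^{\mp\eta x}u\in L^2(\R\times Y)\}.
\]
The \emph{center space} $\M(E,\omega)$ consists of the real solutions $u\in\X$ of $(H_\omega-E)u=0$.
\end{definition}

Thus $\X_\pm\subset\X$, the elements of $\X_-$ are small at $+\infty$, and those of $\X_+$ are small at $-\infty$. We use the translation, the low-mode Cauchy data and the Wronskian
\[
(\tau u)(x,y)=u(x+1,y),\qquad \Pi u=\bigl(u_j(0),u_j'(0)\bigr)_{j\le m},\qquad
W(u,v)=\int_Y(v\,\partial_xu-u\,\partial_xv)\,dy.
\]

\begin{theorem}\label{thm:center}
Let $m$ be admissible and $E<\mu_*/2$.
\begin{enumerate}
\item \emph{Global frame.} The map $\Pi:\M(E,\omega)\to\R^{2m}$ is an isomorphism. Its inverse $U(E,\omega)$ defines the \emph{center cocycle} $A$ by
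\[
\tau U(E,\omega)=U(E,T\omega)A(E,\omega).
\]
\item \emph{Regularity.} $A$ is continuous in $(E,\omega)$ and real analytic in $E$. For $E,E'$ in a compact interval,
\begin{equation}\label{eq:holder}
\|A(E,\omega)-A(E',\omega')\|\le C\bigl(|E-E'|+e^{-cn}\bigr)\quad\text{if }\omega=\omega'\text{ on }[-n,n].
\end{equation}
\item \emph{Symplectic structure.} $W$ is a symplectic form on $\M(E,\omega)$, and $\tau$ preserves it.
\item \emph{Holonomies.} If $\omega_n=\omega'_n$ for all large $n$, then for each $u\in\M(E,\omega)$ there is a unique $h^s_{\omega,\omega'}u\in\M(E,\omega')$ with $h^s_{\omega,\omega'}u-u\in\X_-$. The maps $h^s$ are symplectic and satisfy
\[
h^s_{\omega',\omega''}h^s_{\omega,\omega'}=h^s_{\omega,\omega''},\qquad \tau h^s_{\omega,\omega'}=h^s_{T\omega,T\omega'}\tau .
\]
In the frame $U$ they are real analytic in $E$, and jointly continuous on the set of $(E,\omega,\omega')$ with $\omega=\omega'$ on $[0,\infty)$. The same holds for maps $h^u_{\omega,\omega'}$, defined with $\X_+$ when $\omega_n=\omega_n'$ for all sufficiently negative $n$.
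\end{enumerate}
\end{theorem}

\begin{remark}
Reductions of elliptic equations in a strip to finite dimension, based on transverse spectral gaps, are familiar in spatial dynamics; see Mielke \cite{Mielke}. For the random problem the essential part is (4). The matrices $A(E,T^n\omega)$ are not independent, and the holonomies replace independence. They exist without any bunching condition.
\end{remark}

\subsection{Positivity of the center exponents}

Let $\ba\in\Omega$ be the constant sequence with value $a$, and let $[V_\ba](y)=\int_0^1V_\ba(x,y)\,dx$. We introduce two conditions on the cross-section:
\begin{itemize}
\item[(H2)] $\limsup_{j\to\infty}(\mu_{j+1}-\mu_j)>4B$;
\item[(H3)] all eigenvalues of $H_\perp+[V_\ba]$ on $L^2(Y)$ are simple.
\end{itemize}
Both hold automatically when $Y$ is an interval. The gaps then tend to infinity, and Dirichlet Sturm--Liouville eigenvalues are simple.

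Write $A_n$ for the iterates of $A$, and $\gamma_1(E)\ge\dots\ge\gamma_{2m}(E)$ for its Lyapunov exponents. By symplectic symmetry $\gamma_m\ge0$.

\begin{theorem}\label{thm:positive}
Assume {\rm(H1)} and {\rm(H3)}, and let $m$ be admissible. There is a set $\mathcal E_m$, with $\mathcal E_m\cap(-\infty,e]$ finite for each $e<\mu_*/2$, such that every $E_0\in(-\infty,\mu_*/2)\setminus\mathcal E_m$ has the following properties.
\begin{enumerate}
\item $\gamma_m(E_0)>0$.
\item There are a neighborhood $I$ of $E_0$ and constants $\gamma,c,C>0$ such that, for all $E\in I$ and $\ell\ge1$, the inequality
\begin{equation}\label{eq:hyp}
\max_\pm|A_{\pm\ell}(E,\omega)v|\ge e^{2\gamma\ell}|v|\qquad\text{for all }v\in\R^{2m}
\end{equation}
holds with probability at least $1-Ce^{-c\ell}$.
\end{enumerate}
\end{theorem}

Exceptional energies cannot be avoided. If the potential does not depend on $y$, the operator is a direct sum of one-dimensional models, and these can have energies at which the exponent vanishes \cite{DSS}.

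\subsection{Main spectral applications}

We say that $H_\omega$ has \emph{Anderson localization} if its spectrum is pure point and every eigenfunction satisfies $\|\chi_nu\|\le C_ue^{-c_u|n|}$ with $c_u>0$. Here $\chi_n$ is the indicator of $[n,n+1)\times Y$. The following problem is raised by Boumaza and Stolz \cite{BS}, and it motivates the work surveyed in \cite{B23}.

\begin{problem}\label{prob}
Does the Anderson model on a continuum strip have Anderson localization at all energies?
\end{problem}

\begin{theorem}\label{thm:strip}
Let $Y$ be a bounded interval and assume {\rm(H1)}.
\begin{enumerate}
\item For almost every $\omega$, the operator $H_\omega$ has Anderson localization.
\item There is a set $\mathcal E\subset\R$ without accumulation points such that, for every compact interval $I\subset\R\setminus\mathcal E$, there are $c,C>0$ with
\[
\EE\,\sup_{t\in\R}\bigl\|\chi_n\,e^{-itH_\omega}\mathbf 1_I(H_\omega)\,\chi_{n'}\bigr\|\le Ce^{-c|n-n'|}\qquad(n,n'\in\Z).
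\]
\end{enumerate}
\end{theorem}

To our knowledge, Problem~\ref{prob} was open even for smooth single-site distributions, apart from separable models. Earlier results fall into three groups.

\textbf{Finitely many channels:} For singular distributions, localization at all energies is due to Carmona, Klein and Martinelli \cite{CKM} on $\Z$, and to Damanik, Sims and Stolz \cite{DSS} on $\R$. On lattice strips it was proved by Klein, Lacroix and Speis \cite{KLS}, using the theorem of Goldsheid and Margulis \cite{GM}; see also Macera and Sodin \cite{MS}. Boumaza and Stolz \cite{BS} and Boumaza \cite{B09} studied particular systems of finitely many coupled ordinary differential equations. All these proofs use products of independent matrices.

\textbf{Spectral edges:} For partial differential operators, multi-scale analysis gives localization near the bottom of the spectrum. We refer to Kleespies and Stollmann \cite{KS} for random waveguides, and to Bourgain and Kenig \cite{BK} and Germinet and Klein \cite{GK} for singular distributions in $\R^d$. The lattice Bernoulli model in general dimension is treated in \cite{LLZ}. The initial estimate in these works is not available at general energies.

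\textbf{Lattice models without a transfer matrix:} Pure point spectrum at every disorder strength has recently been obtained for power-law hopping on $\Z$ by Jiang and Shi \cite{JS}, and for the Anderson model on $\Z^2$ in the preprint \cite{OAI}. Both concern uniformly distributed potentials on a lattice, and neither covers \eqref{eq:H}.

Theorem~\ref{thm:strip} is a special case of the next result.

\begin{theorem}\label{thm:general}
The conclusions of Theorem~\ref{thm:strip} hold for every cross-section $Y$ under {\rm(H1)}, {\rm(H2)} and {\rm(H3)}.
\end{theorem}

In a three-dimensional wire this gives localization at all energies for weak disorder.

\begin{corollary}\label{cor:wire}
Let $Y\subset\R^2$ have simple Dirichlet spectrum. Suppose that $V_{\rm per}=0$, that {\rm(H1)} holds with $a=0$, and that $B<\pi/|Y|$. Then the conclusions of Theorem~\ref{thm:strip} hold.
\end{corollary}

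Indeed, (H3) is assumed, and (H2) follows from Weyl's law $\mu_j\sim4\pi j/|Y|$. We do not treat wires that violate (H2) or (H3).

\section{Strategy of the Proofs}

\subsection{Reduction to the center}
The symbol of the free operator is $k^2+H_\perp-E$. On the lines $\operatorname{Im}k=\pm\eta$ its inverse is bounded by $2/(\mu_{m+1}-\mu_m)$. These lines play the role of the two circles in \cite{LWYZ}. A Neumann series then inverts $H_\omega-E$ on $\X_+$ and on $\X_-$ for every $\omega$. The difference of the two inverses takes values in the center space, and each inverse separately produces one of the two holonomies. Every polynomially bounded solution lies in the center space, so the reduction loses no spectral information.

\subsection{Twisting}
In a wide strip at high energy, many channels are open, and one must show that none of them stays transparent. We compare a periodic configuration with the same configuration carrying one impurity. Their holonomies give a symplectic matrix $g$, and we ask that $g$ and the period map put Lagrangian subspaces in general position. This is a Lagrangian version of the twisting condition of Bonatti--Viana \cite{BV} and Avila--Viana \cite{AV}.

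Twisting fails only on an algebraic set of matrices, and the center cocycle is analytic on the whole half-line $(-\infty,\mu_*/2)$. It is therefore enough to check twisting as $E\to-\infty$. There the resolvent is a positive operator, and the sign of $F$ gives the result. Analyticity in the energy is used in a similar way in \cite{DSS,ADZ}.

\subsection{Positivity and localization}
Suppose that $\gamma_m=0$. Theorems of Zimmer and Ledrappier then produce two finite families of complex Lagrangian subspaces. One depends only on the past, the other only on the future, and they always intersect. Twisting forbids this. Combined with an argument of Furstenberg and Kifer \cite{FK}, twisting also gives large deviation estimates. Finally we eliminate the energy by conditioning on finite-volume eigenvalues, as is done in one dimension in \cite{BDF,GZ}. No regularity of $\varrho$ is used.

\section{Preliminaries}

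\subsection{Notations}
Constants $c,C>0$ may change from line to line. We omit $E$ from the notation when it is fixed.

\begin{center}
\begin{tabular}{lll}
\toprule
\textbf{Symbol}&\textbf{Meaning}&\textbf{Reference}\\
\midrule
$H_0$&Dirichlet Laplacian on $\R\times Y$&Section~\ref{sec:sol}\\
$\M,\ U,\ A$&center space, frame, center cocycle&Theorem~\ref{thm:center}\\
$h^s,\ h^u$&stable and unstable holonomies&Theorem~\ref{thm:center}\\
$R^\pm_\omega$&inverse of $H_\omega-E$ on $\X_\pm$&Lemma~\ref{lem:symbol}\\
$\ba,\ \bb$&periodic and one-impurity configurations&Section~\ref{sec:twist}\\
$P,\ g$&period map and holonomy loop&\eqref{eq:Pg}\\
$\|u\|_*$&$\|\langle x\rangle^{-1}u\|_{L^2}$, where $\langle x\rangle=(1+x^2)^{1/2}$&Section~\ref{sec:expansion}\\
\bottomrule
\end{tabular}
\end{center}

\subsection{Solutions and Wronskians}\label{sec:sol}
Let $H_0=-\partial_x^2+H_\perp$. Equations $(H_\omega-E)u=h$, with $u$ and $h$ square integrable on bounded sets, are understood mode by mode in the sense of distributions. Then $\chi u\in\operatorname{dom}H_0$ for every $\chi\in C_c^\infty(\R)$. Caccioppoli's inequality and the equations for $u_1,\dots,u_m$ give
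\begin{equation}\label{eq:local}
\begin{aligned}
\|\partial_xu\|_{L^2(|x|<1)}&\le C\bigl(\|u\|_{L^2(|x|<2)}+\|h\|_{L^2(|x|<2)}\bigr),\\
|\Pi u|&\le C\bigl(\|u\|_{L^2(|x|<1)}+\|h\|_{L^2(|x|<1)}\bigr),
\end{aligned}
\end{equation}
with $C$ independent of $\omega$ and locally uniform in $E$. Write $W_x$ for the Wronskian at the section $x$. Green's identity reads
\begin{equation}\label{eq:green}
\frac{d}{dx}W_x(u,v)=\int_Y\bigl(u\,(H_\omega-E)v-v\,(H_\omega-E)u\bigr)\,dy .
\end{equation}
In particular, the Wronskian of two solutions does not depend on $x$.

\begin{lemma}\label{lem:vanish}
Let $u\in\X$ and $v\in\X_-$ both solve $(H_\omega-E)(\cdot)=0$ for $x>x_0$. Then $W_x(u,v)=0$ for $x>x_0$. The same holds for $x<x_0$ with $\X_+$ in place of $\X_-$.
\end{lemma}

\begin{proof}
The Wronskian is constant on the half-line. By \eqref{eq:local} and the Cauchy--Schwarz inequality it is integrable near $+\infty$.
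\end{proof}

\subsection{Symplectic cocycles}
For a bounded symplectic cocycle over $(\Omega,T,\PP)$, Oseledets' theorem gives a measurable invariant splitting $E^u\oplus E^0\oplus E^s$ according to the sign of the exponents. The spaces $E^u$ and $E^s$ are isotropic and have the same dimension. The space $E^0$ is symplectic and is skew-orthogonal to both. The spaces $E^s$ and $E^0\oplus E^s$ are determined by forward iterates, and $E^u$ and $E^u\oplus E^0$ by backward iterates.

We use two further results. The first is Ledrappier's invariance principle, which we state for the shift.

\begin{theorem}[\cite{Led}]\label{thm:led}
Let $D:\Omega\to\mathrm{GL}(N,\R)$ be measurable, with $D^{\pm1}$ bounded, and let it depend only on $(\omega_n)_{n\ge0}$. Suppose that all Lyapunov exponents of $(T,D)$ coincide. Consider a probability measure on $\Omega\times\R P^{N-1}$ that projects to $\PP$ and is invariant under the projectivized cocycle. Then its conditional measures on the fibers depend only on $(\omega_n)_{n\ge0}$, up to a null set.
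\end{theorem}

\begin{theorem}[{\cite[Section~9.2]{Zim}}]\label{thm:zim}
Every measurable $\Sp(2k,\R)$-valued cocycle over an ergodic invertible probability-preserving transformation is measurably conjugate, within $\Sp(2k,\R)$, to a cocycle with values in an amenable real algebraic subgroup.
\end{theorem}

A \emph{complex Lagrangian} is a $k$-dimensional subspace of $\C^{2k}$ that is isotropic for the complex bilinear extension of the symplectic form.

\begin{lemma}\label{lem:amen}
Let $p_k=2^kk!$. Every amenable real algebraic subgroup $G\subset\Sp(2k,\R)$ has an orbit of at most $p_k$ complex Lagrangians.
\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. A compact $G$ is conjugate into $\mathrm U(k)$, which preserves the $i$-eigenspace of the standard complex structure. So let $G$ be non-compact. We claim that a subgroup $G'$ of index at most $2k$ preserves a nonzero isotropic subspace $N\subset\R^{2k}$.

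Suppose first that the unipotent radical of $G$ is nontrivial, and let $Z$ be its space of fixed vectors. The skew-orthogonal complement $Z^\perp$ is nonzero and invariant, so it contains a nonzero fixed vector. We take $N=Z\cap Z^\perp$ and $G'=G$.

Otherwise $G$ is reductive. By amenability it has no non-compact simple factor, so the maximal central split torus of its identity component is nontrivial. The group $G$ permutes the weight spaces of this torus, and there are at most $2k$ of them. A weight space with nontrivial weight is isotropic. We take it as $N$, and its stabilizer as $G'$.

The image of $G'$ in $\Sp(N^\perp/N)$ has finite index in its Zariski closure, which is therefore amenable. Apply the induction hypothesis and lift the resulting Lagrangian to $N^\perp\otimes\C$. Its $G$-orbit has at most $2kp_{k-1}=p_k$ elements.
\end{proof}

\subsection{Generalized eigenfunctions}\label{sec:expansion}
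The heat kernel of $H_\omega$ at time one is at most $e^B$ times that of $H_0$. Hence, for every bounded interval $I$,
\begin{equation}\label{eq:HS}
\sup_\omega\bigl\|\langle x\rangle^{-1}\mathbf 1_I(H_\omega)\bigr\|_{\rm HS}<\infty .
\end{equation}
By the eigenfunction expansion theorem \cite{PSW}, it follows that for spectrally almost every $E$ there is a solution $u\ne0$ of $(H_\omega-E)u=0$ with $\|u\|_*<\infty$. Since $H_\omega$ is real, $u$ can be taken real.

\section{The Transverse Gap and the Center Bundle}

In this section we prove Theorem~\ref{thm:center}. Fix an admissible $m$ and $E<\mu_*/2$, and put $d_*=(\mu_{m+1}-\mu_m)/2$. Then $d_*>2B$.

\subsection{The symbol}

\begin{lemma}\label{lem:symbol}
For every $\omega$ and $h\in\X_\pm$, there is a unique $R^\pm_\omega h\in\X_\pm$ with $(H_\omega-E)R_\omega^\pm h=h$. Moreover $\|R^\pm_\omega\|\le2/d_*$.
\end{lemma}

\begin{proof}
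After conjugation by $e^{\pm\eta x}$, the operator $H_0-E$ acts on the $j$-th mode as the Fourier multiplier $k^2+\mu_j-\mu_*\mp2i\eta k$. Its squared modulus is
\[
k^4+2k^2(\mu_j+\mu_*-2E)+(\mu_j-\mu_*)^2\ge d_*^2 .
\]
So $H_0-E$ has an inverse $R_0^\pm$ on $\X_\pm$ of norm at most $1/d_*$. As $B/d_*<1/2$, we may take $R^\pm_\omega=(\mathrm{Id}+R_0^\pm V_\omega)^{-1}R^\pm_0$.
\end{proof}

Put $\kappa_j=\sqrt{\mu_j-E}$. For $j>m$ we have $\kappa_j>\eta$, and both operators $R_0^\pm$ act on the $j$-th mode by convolution with $e^{-\kappa_j|x|}/(2\kappa_j)$. For $j\le m$ we have $|\operatorname{Re}\kappa_j|<\eta$, and $R_0^\pm$ acts by convolution with $\mp\mathbf 1_{\{\pm x>0\}}\sinh(\kappa_jx)/\kappa_j$.

\begin{lemma}\label{lem:G}
There is an operator $\mathcal G$ on $\X$ with $(H_0-E)\mathcal G=\mathrm{Id}$, $\Pi\mathcal G=0$ and $\|\mathcal G\|\le2/d_*$.
\end{lemma}

\begin{proof}
On the modes $j\le m$, set $\mathcal Gh=R_0^+(\mathbf 1_{\{x>0\}}h)+R_0^-(\mathbf 1_{\{x<0\}}h)$. The two terms are supported on opposite half-lines and have zero Cauchy data at $x=0$. The norm is at most $1/d_*$. On a mode $j>m$, use the convolution above. Since $e^{-\eta|x|}\le e^{\eta|x-x'|}e^{-\eta|x'|}$, Young's inequality bounds its norm on $\X$ by
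\[
\frac1{\kappa_j(\kappa_j-\eta)}\le\frac2{\kappa_j^2-\eta^2}\le\frac2{d_*}.\qedhere
\]
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:center}}
(1) The solutions of $(H_0-E)u=0$ in $\X$ are exactly those involving only the modes $j\le m$. Let $U_0$ parametrize them by their Cauchy data. A function $u\in\X$ lies in $\M(E,\omega)$ and has $\Pi u=v$ if and only if $u+\mathcal GV_\omega u=U_0v$. Since $\|\mathcal GV_\omega\|\le2B/d_*<1$, this equation has exactly one solution, and
\begin{equation}\label{eq:frame}
U(E,\omega)=(\mathrm{Id}+\mathcal GV_\omega)^{-1}U_0 .
\end{equation}
The translation $\tau$ maps $\M(E,\omega)$ onto $\M(E,T\omega)$, so $A=\Pi\tau U$ is invertible.

(2) The preceding estimates remain valid if $\mu_*$ is replaced by a nearby number, that is, if $\eta$ is slightly changed. The resulting center spaces are nested and have the same dimension, so they coincide. The operators $R^\pm_\omega$ for two such weights are given by the same Neumann series, so they agree on their common domain.

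We may therefore keep $\eta$ fixed while the energy moves to a nearby value $E'$, and absorb $E-E'$ into the potential. The Neumann series then show that $U$ and $R_\omega^\pm$ are holomorphic in $E'$, with bounds uniform in $\omega$. Next,
\[
U(E,\omega)-U(E,\omega')=(\mathrm{Id}+\mathcal GV_\omega)^{-1}\mathcal G\,(V_{\omega'}-V_\omega)U(E,\omega').
\]
The columns of $U(E,\omega')$ are uniformly bounded for a weight $\eta'<\eta$. If $\omega=\omega'$ on $[-n,n]$, the right side is thus $O(e^{-(\eta-\eta')n})$ in $\X$. By dominated convergence, multiplication by $V_\omega$ is strongly continuous in $\omega$, and hence so are $U$ and $R^\pm_\omega$. Together with \eqref{eq:local}, this proves (2).

(3) The Wronskian is antisymmetric, and it is preserved by $\tau$ because it does not depend on $x$. Let $u\in\M(E,\omega)$, and let $h\in L^2$ be real with bounded support. Then $(R^+_\omega-R^-_\omega)h\in\M(E,\omega)$. By Lemma~\ref{lem:vanish}, $W_x(u,R^-_\omega h)=0$ to the right of the support of $h$, and $W_x(u,R^+_\omega h)=0$ to the left of it. Integrating \eqref{eq:green} gives
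\[
W\bigl(u,(R^+_\omega-R^-_\omega)h\bigr)=\int uh .
\]
If $W(u,\cdot)$ vanishes on $\M(E,\omega)$, it follows that $u=0$.

(4) The function $(V_{\omega'}-V_\omega)u$ lies in $\X$ and vanishes for large $x$, so it lies in $\X_-$. Set
\begin{equation}\label{eq:hol}
h^s_{\omega,\omega'}u=u-R^-_{\omega'}(V_{\omega'}-V_\omega)u .
\end{equation}
This is an element of $\M(E,\omega')$ that differs from $u$ by an element of $\X_-$. It is the only one, since $H_{\omega'}-E$ is injective on $\X_-$. Uniqueness gives the two algebraic identities. Evaluating Wronskians at large $x$ and using Lemma~\ref{lem:vanish}, we see that $h^s$ preserves $W$. Analyticity and continuity follow from \eqref{eq:hol} and the proof of (2). The construction of $h^u$ is symmetric. \qed

\subsection{Past and future coordinates}\label{sec:coord}
Write $\omega=(\omega^-,\omega^+)$, where $\omega^-=(\omega_n)_{n<0}$ and $\omega^+=(\omega_n)_{n\ge0}$. Put $\omega^u=(\omega^-,\ba^+)$ and $\omega^s=(\ba^-,\omega^+)$. We call
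\[
\Pi\,h^u_{\omega,\omega^u}:\M(\omega)\to\R^{2m}\qquad\text{and}\qquad\Pi\,h^s_{\omega,\omega^s}:\M(\omega)\to\R^{2m}
\]
the \emph{past} and \emph{future coordinates}. They differ from $\Pi$ by invertible matrices that are continuous in $(E,\omega)$. By Theorem~\ref{thm:center}(4), the cocycle is given in these coordinates by
\[
A^-(\omega)=\Pi\,h^u_{T(\omega^u),(T\omega)^u}\,\tau\,U(\omega^u),\qquad
A^+(\omega)=\Pi\,h^s_{T(\omega^s),(T\omega)^s}\,\tau\,U(\omega^s).
\]
Thus $A^+(\omega)$ depends only on $\omega^+$, and $A^-(\omega)$ depends only on $(\omega^-,\omega_0)$. In particular, the inverse cocycle $A^-(T^{-1}\omega)^{-1}$ depends only on $\omega^-$. The form $W$ depends only on $\omega^-$ in past coordinates, and only on $\omega^+$ in future coordinates.

\section{Twisting of the Holonomies}\label{sec:twist}

From now on we assume (H1) and (H3). Let $\bb$ be the configuration with $\bb_0=b$ and $\bb_n=a$ for $n\ne0$, so that $V_\bb=V_\ba+F$. Define two symplectic maps of $\M(E,\ba)$ by
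\begin{equation}\label{eq:Pg}
P=\tau|_{\M(E,\ba)},\qquad g=h^s_{\bb,\ba}\,h^u_{\ba,\bb}.
\end{equation}

\begin{definition}
An energy $E$ is \emph{$p$-twisting} if, for any complex Lagrangians $\Lambda_1,\dots,\Lambda_p$ and $\Lambda_1',\dots,\Lambda'_p$ in $\M(E,\ba)\otimes\C$, there are $j,k\ge0$ such that
\[
P^kgP^j\Lambda_i\cap\Lambda'_{i'}=\{0\}\qquad\text{for all }1\le i,i'\le p .
\]
\end{definition}

A $p$-twisting energy is also $p'$-twisting for $p'\le p$. The main result of this section is the following.

\begin{proposition}\label{prop:twist}
For every $p\ge1$ and $e<\mu_*/2$, all but finitely many $E\le e$ are $p$-twisting.
\end{proposition}

\subsection{Floquet solutions below the spectrum}
Let $\lambda_1<\lambda_2<\cdots$ be the eigenvalues of $H_\perp+[V_\ba]$, with real normalized eigenfunctions $\psi_j$.

\begin{lemma}\label{lem:floquet}
Let $E=-\kappa^2$ with $\kappa$ large. Then $\M(E,\ba)$ has a basis
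\[
e_j^\pm=e^{\pm s_jx}q_j^\pm,\qquad1\le j\le m,
\]
where $q_j^\pm$ is $1$-periodic in $x$ and $0<s_1<\dots<s_m$. As $\kappa\to\infty$, we have $s_j-\kappa\to0$ and $q_j^\pm\to\psi_j$ in $L^2([0,1]\times Y)$. The numbers $W_j=W(e_j^+,e_j^-)$ satisfy $0<|W_j|\le C\kappa$, and all other pairs of basis vectors have zero Wronskian.
\end{lemma}

\begin{proof}
Let $\lambda$ range over a bounded real interval, and let $s=\pm\sqrt{\kappa^2+\lambda}$. For periodic $q$, the function $e^{sx}q$ is a solution if and only if
\begin{equation}\label{eq:cell}
(-\partial_x^2-2s\partial_x+H_\perp+V_\ba-\lambda)q=0 .
\end{equation}
Write $[q]$ for the average of $q$ in $x$. On the Fourier mode $e^{ikx}$, $k\in2\pi\Z\setminus\{0\}$, the symbol of $-\partial_x^2-2s\partial_x+H_\perp-\lambda$ has imaginary part $-2sk$. So the compression of the operator in \eqref{eq:cell} to functions of zero average has an inverse of norm $O(1/\kappa)$. Eliminating $q-[q]$, we find that \eqref{eq:cell} reduces to
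\[
\bigl(H_\perp+[V_\ba]+\Theta(\lambda)\bigr)[q]=\lambda[q],\qquad \|q-[q]\|\le C\kappa^{-1}\|[q]\|.
\]
Here $\Theta(\lambda)$ is a real operator on $L^2(Y)$, continuous in $\lambda$, of norm $O(1/\kappa)$.

By (H3), the operator on the left has exactly one eigenvalue near $\lambda_j$. This eigenvalue is real, is continuous in $\lambda$, and equals $\lambda_j+O(1/\kappa)$. Its real eigenvector is $\psi_j+O(1/\kappa)$. By the intermediate value theorem, the eigenvalue equals $\lambda$ for some $\lambda=\lambda_j+O(1/\kappa)$. For each sign we obtain a solution $e^{\pm s_j^\pm x}q_j^\pm$ with
\[
(s_j^\pm)^2=\kappa^2+\lambda_j+O(1/\kappa),\qquad q_j^\pm=\psi_j+O(1/\kappa).
\]
The bound on the symbol also gives $\|\partial_xq_j^\pm\|=O(1/\kappa)$.

Since $\lambda_m\le\mu_m+B<\mu_*$, we have $s_j^\pm<\eta$ for $j\le m$. These solutions therefore lie in $\M(E,\ba)$. They are eigenvectors of $P$ with $2m$ distinct eigenvalues, so they form a basis. As $P$ is symplectic, its spectrum is invariant under inversion, and hence $s_j^+=s_j^-$. Two eigenvectors can have nonzero Wronskian only if their eigenvalues are reciprocal, and $W_j\ne0$ by non-degeneracy. Averaging $W_x(e_j^+,e_j^-)$ over one period gives $|W_j|\le C\kappa$.
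\end{proof}

\begin{lemma}\label{lem:indep}
The functions $\psi_1,\dots,\psi_m$ are linearly independent on every subset of $Y$ of positive measure.
\end{lemma}

\begin{proof}
Suppose that $\psi=\sum c_j\psi_j$ vanishes on such a set $Z$. Since $\psi\in H^2_{\rm loc}$, we have $\Delta\psi=0$ almost everywhere on $Z$. Hence $\sum\lambda_jc_j\psi_j=0$ almost everywhere on $Z$. Repeating this step and using the Vandermonde determinant, we get $c_j\psi_j=0$ almost everywhere on $Z$ for each $j$. The zero set of an eigenfunction has measure zero. For $d=1$ this follows from uniqueness for ordinary differential equations, and in general it is proved in \cite{FG}. Thus $c_j=0$.
\end{proof}

\subsection{Scattering by one impurity}
By Lemma~\ref{lem:floquet}, a $P$-invariant complex Lagrangian is spanned by a choice of one of $e_j^+,e_j^-$ for each $j$.

\begin{lemma}\label{lem:scatter}
Let $E=-\kappa^2$ with $\kappa$ sufficiently large. Then $g\Lambda\cap\Lambda'=\{0\}$ for all $P$-invariant complex Lagrangians $\Lambda,\Lambda'$.
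\end{lemma}

\begin{proof}
Let $u\in\M(E,\bb)\otimes\C$ satisfy $u^-:=h^u_{\bb,\ba}u\in\Lambda$ and $u^+:=h^s_{\bb,\ba}u\in\Lambda'$. We must show that $u=0$. Let $G=(H_\ba-E)^{-1}$ be the resolvent on $L^2$, and put
\[
z=GFu,\qquad w=u+z .
\]
Then $w\in\M(E,\ba)\otimes\C$, so we can write $w=\sum_j(\alpha_je_j^++\beta_je_j^-)$. We estimate $\int\bar w\,Fu$ from above and from below.

\textbf{1. An identity.} The solution $w-u^+=z+(u-u^+)$ is square integrable on $\{x>0\}$, so $w-u^+=\sum\beta_j'e_j^-$. In the same way $w-u^-=\sum\alpha'_je_j^+$. Since $z-(w-u^\pm)\in\X_\mp$, Lemma~\ref{lem:vanish} shows that $W_x(\bar w,z)=W(\bar w,w-u^\pm)$ for large $\pm x$. By \eqref{eq:green},
\[
\int\bar w\,Fu=W(\bar w,w-u^+)-W(\bar w,w-u^-)=\sum_jW_j\bigl(\bar\alpha_j\beta_j'+\bar\beta_j\alpha_j'\bigr).
\]
The condition $u^+\in\Lambda'$ implies that $\alpha_j=0$ or $\beta_j'=\beta_j$ for each $j$. The condition $u^-\in\Lambda$ implies that $\beta_j=0$ or $\alpha'_j=\alpha_j$. In all cases,
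\begin{equation}\label{eq:upper}
\int\bar w\,Fu=2\sum_jW_j\operatorname{Re}(\bar\alpha_j\beta_j)\le C\kappa|\alpha||\beta| .
\end{equation}

\textbf{2. Positivity.} We have $F^{1/2}w=(\mathrm{Id}+F^{1/2}GF^{1/2})F^{1/2}u$, and $0\le F^{1/2}GF^{1/2}\le\mathrm{Id}$ for large $\kappa$. Therefore
\begin{equation}\label{eq:lower}
\int\bar w\,Fu\ge\frac12\int F|w|^2 .
\end{equation}

\textbf{3. Exponential gain.} By (H1), there are $x_0\in\R$, $\delta>0$ and bounded sets $Z_\pm\subset\{\pm(x-x_0)\ge\delta\}$ of positive measure on which $F\ge\delta$. Put $N_+=e^{\kappa x_0}|\alpha|$ and $N_-=e^{-\kappa x_0}|\beta|$. Suppose that $N_+\ge N_-$; the other case is symmetric and uses $Z_-$. By Lemma~\ref{lem:floquet}, $e^{\mp\kappa x}e_j^\pm\to\psi_j$ in $L^2(Z_+)$. The limits are linearly independent there, by Lemma~\ref{lem:indep} and Fubini's theorem. Hence, for large $\kappa$,
\[
\bigl\|e^{-\kappa(x-x_0)}w\bigr\|_{L^2(Z_+)}\ge cN_+-Ce^{-2\kappa\delta}N_-\ge\frac c2N_+ .
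\]
It follows that $\int F|w|^2\ge c'e^{2\kappa\delta}\max(N_+,N_-)^2$, with $c'>0$ independent of $\kappa$.

Since $|\alpha||\beta|=N_+N_-$, this is compatible with \eqref{eq:upper} and \eqref{eq:lower} for large $\kappa$ only if $w=0$. Then $F^{1/2}u=0$, so $z=0$ and $u=0$.
\end{proof}

\subsection*{Proof of Proposition~\ref{prop:twist}}
Let $E$ be sufficiently negative. Then $P$ has distinct positive eigenvalues. For any complex Lagrangians $\Lambda,\Lambda'$, the sequences $P^j\Lambda$ and $P^{-k}\Lambda'$ therefore converge to $P$-invariant complex Lagrangians. Transversality is an open condition, so Lemma~\ref{lem:scatter} shows that $E$ is $p$-twisting for every $p$.

Now represent $P$, $g$ and $W$ by matrices in the frame $U(E,\ba)$. Consider the tuples $(P,g,W,\Lambda_1,\dots,\Lambda_p,\Lambda_1',\dots,\Lambda'_p)$ consisting of three complex matrices and $2p$ subspaces of $\C^{2m}$ of dimension $m$. Impose the conditions that the subspaces be $W$-isotropic and that
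\[
\prod_{i,i'}\det\bigl(P^kgP^j\Lambda_i,\ \Lambda'_{i'}\bigr)=0\qquad\text{for all }j,k\ge0,
\]
where each subspace is represented by a basis. These are algebraic conditions. Since Grassmannians are projective varieties, the projection of this set to the space of triples $(P,g,W)$ is Zariski closed.

An energy fails to be $p$-twisting exactly when its triple lies in this projection. By Theorem~\ref{thm:center}, the triple is real analytic in $E\in(-\infty,\mu_*/2)$, and we have seen that it avoids the projection for all sufficiently negative $E$. The energies that are not $p$-twisting are thus among the zeros of a nonzero analytic function, and they are bounded below. \qed

\section{Positivity and Large Deviations}

In this section we prove Theorem~\ref{thm:positive}. Let $\mathcal E_m$ be the set of energies $E<\mu_*/2$ that are not $p_m$-twisting, with $p_m$ as in Lemma~\ref{lem:amen}. By Proposition~\ref{prop:twist} it has the required finiteness property. Fix $E_0<\mu_*/2$ outside $\mathcal E_m$. Unless another energy is indicated, we work at $E_0$.

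\subsection{Transversality of past and future}
Let $\mathcal L_p$ be the compact space of all $(\omega,\Lambda_1,\dots,\Lambda_p)$ such that the $\Lambda_i$ are complex Lagrangians in $\M(\omega)\otimes\C$. The translation $\tau$ induces a homeomorphism of $\mathcal L_p$ covering $T$. Consider an invariant probability measure on $\mathcal L_p$ that projects to $\PP$. We call it a \emph{$u$-state} if, in past coordinates, its conditional measures depend only on $\omega^-$. We call it an \emph{$s$-state} if, in future coordinates, they depend only on $\omega^+$.

\begin{lemma}\label{lem:states}
Let $p\le p_m$. Let $\nu^-$ be a $u$-state and $\nu^+$ an $s$-state on $\mathcal L_p$. Then the set of $(\omega,(\Lambda_i),(\Lambda'_{i}))$ such that $\Lambda_i\cap\Lambda'_{i'}=\{0\}$ for all $i,i'$ has positive measure for $\int\nu^-_\omega\otimes\nu^+_\omega\,d\PP(\omega)$.
\end{lemma}

\begin{proof}
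Let $\mathcal F^\pm$ be the support of $\nu^\pm$. These sets are compact and invariant, and they project onto $\Omega$. In particular, their fibers $\mathcal F^\pm_\ba$ over $\ba$ are nonempty and invariant under $P$ and $P^{-1}$.

In past coordinates, $\nu^-$ is the product of a measure in $(\omega^-,(\Lambda_i))$ and the law of $\omega^+$. Its support is the corresponding product. Hence $\mathcal F^-_{\omega'}=h^u_{\omega,\omega'}\mathcal F^-_\omega$ whenever $\omega$ and $\omega'$ have the same past. The symmetric statement holds for $\mathcal F^+$. Now $\bb$ has the same past as $\ba$, and $T\bb$ has the same future as $\ba$. Since the holonomies commute with $\tau$, we get
\[
\mathcal F^-_\bb=h^u_{\ba,\bb}\mathcal F^-_\ba,\qquad\mathcal F^+_\bb=h^s_{\ba,\bb}\mathcal F^+_\ba .
\]
Choose $(\Lambda_i)\in\mathcal F^-_\ba$ and $(\Lambda_i')\in\mathcal F^+_\ba$, and take $j,k$ as in the definition of twisting. Then $(h^u_{\ba,\bb}P^j\Lambda_i)\in\mathcal F_\bb^-$ and $(h^s_{\ba,\bb}P^{-k}\Lambda'_{i})\in\mathcal F^+_\bb$, and each member of the first tuple is transversal to each member of the second.

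Finally, use past coordinates for the first tuple and future coordinates for the second. The joint measure is then the product of a measure in $(\omega^-,(\Lambda_i))$ and a measure in $(\omega^+,(\Lambda'_i))$. So the point just constructed lies in its support. Since transversality is an open condition, the lemma follows.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:positive}(1)}
Suppose that $\gamma_m(E_0)=0$. Then the Oseledets space $E^0$ has dimension $2k>0$. Choose a measurable symplectic frame in $E^0$, and apply Theorem~\ref{thm:zim} and Lemma~\ref{lem:amen}. We obtain a measurable invariant family of sets
\[
\{N_1(\omega),\dots,N_p(\omega)\},\qquad p\le p_m,
\]
of complex Lagrangians in $E^0(\omega)\otimes\C$.

In future coordinates, the cocycle depends only on $\omega^+$, and hence so do $E^s$ and $E^0\oplus E^s$. Choose an orthonormal frame of the quotient $(E^0\oplus E^s)/E^s$ that depends measurably on $\omega^+$. In this frame the quotient cocycle is bounded, has bounded inverse, depends only on $\omega^+$, and has all exponents zero. The same is true of the $2k$-th real exterior power of its complexification. Each $N_i$, viewed as a real subspace of dimension $2k$, defines a line in this exterior power.

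Apply Theorem~\ref{thm:led} to the uniform measure on these $p$ lines. It shows that the set $\{(E^s\otimes\C)\oplus N_i\}_{i\le p}$ depends only on $\omega^+$ in future coordinates. Its members are complex Lagrangians in $\M(\omega)\otimes\C$, so the uniform measure on its orderings is an $s$-state. Applying the same argument to the inverse cocycle in past coordinates, we find that $\{(E^u\otimes\C)\oplus N_i\}_{i\le p}$ defines a $u$-state.

For almost every $\omega$, the spaces $(E^u\otimes\C)\oplus N_1$ and $(E^s\otimes\C)\oplus N_1$ both contain $N_1\ne\{0\}$. This contradicts Lemma~\ref{lem:states}. \qed

\subsection{Large deviations}
Put $\Gamma_j=\sum_{i\le j}\gamma_i(E_0)$. By symplectic symmetry,
\[
\Gamma_{m-1}=\Gamma_{m+1}=\Gamma_m-\gamma_m(E_0).
\]

\begin{lemma}\label{lem:ldt}
For every $\epsilon>0$ there are a neighborhood $I$ of $E_0$ and $c,C>0$ with the following property. For $E\in I$ and $n\ge1$, outside an event of probability at most $Ce^{-cn}$,
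\[
\|\wedge^jA_n(E,\omega)\|\le e^{n(\Gamma_j+\epsilon)}\quad(0\le j\le2m),\qquad
\|\wedge^mA_n(E,\omega)\|\ge e^{n(\Gamma_m-\epsilon)} .
\]
\end{lemma}

\begin{proof}
\textbf{1. Upper bounds.} Choose $n_0$ with $\EE\log\|\wedge^jA_{n_0}(E_0,\cdot)\|<n_0(\Gamma_j+\epsilon/4)$. By uniform continuity, there is a bounded function of finitely many coordinates of $\omega$, with mean less than $n_0(\Gamma_j+\epsilon/2)$, that dominates $\log\|\wedge^jA_{n_0}(E,\omega)\|$ for all $E$ near $E_0$. Now use submultiplicativity over blocks of length $n_0$. The resulting sum splits into a fixed number of sums of independent variables, and Hoeffding's inequality applies to each.

\textbf{2. A Markov chain.} We work in past coordinates, which changes norms only by a bounded factor. Let $\Xi_E$ be the compact space of pairs $\xi=(\omega^-,\Lambda)$, where $\Lambda$ is a real Lagrangian for the form determined by $(E,\omega^-)$. By Section~\ref{sec:coord}, the rule
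\[
(\omega^-,\Lambda)\longmapsto\bigl((\omega^-,\omega_0),\ A^-(\omega)\Lambda\bigr)
\]
defines a Feller Markov chain on $\Xi_E$, driven by the independent letters $\omega_0,\omega_1,\dots$. Let $\sigma_n(\xi,\omega^+)$ be the logarithm of the factor by which $A^-_n$ expands volume in $\Lambda$. This is a continuous additive cocycle. We claim that, at $E=E_0$,
\begin{equation}\label{eq:FK}
\liminf_{n\to\infty}\ \frac1n\min_\xi\EE\,\sigma_n(\xi,\cdot)\ge\Gamma_m .
\end{equation}

Suppose not. Averaging the laws of the chain started at minimizing points, and passing to a weak limit, we get a stationary measure for which the mean of $\sigma_1$ is less than $\Gamma_m$. By ergodic decomposition we may take it ergodic. Stationarity forces its $\omega^-$-marginal to be the product measure. So its product with the law of $\omega^+$ is an ergodic $u$-state on $\mathcal L_1$, after complexifying $\Lambda$.

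By Theorem~\ref{thm:positive}(1), $E^s$ is Lagrangian, and it defines an $s$-state. Lemma~\ref{lem:states} shows that $\Lambda\cap E^s=\{0\}$ with positive probability. On this event $\sigma_n/n\to\Gamma_m$, by Oseledets' theorem. By Birkhoff's theorem the mean of $\sigma_1$ equals $\Gamma_m$, a contradiction. This proves \eqref{eq:FK}.

\textbf{3. Lower bound.} By \eqref{eq:FK}, there is $n_0$ such that $\EE\,\sigma_{n_0}(\xi,\cdot)>n_0(\Gamma_m-\epsilon/2)$ for all $\xi\in\Xi_{E_0}$. By compactness and continuity, this persists for all $\xi\in\Xi_E$ when $E$ is near $E_0$. The increments of $\sigma$ over successive blocks of length $n_0$ are therefore bounded, and their conditional means exceed $n_0(\Gamma_m-\epsilon/2)$. Azuma's inequality applies uniformly in the starting point. Since $\log\|\wedge^mA_n^-\|\ge\sigma_n$, the lower bound follows.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:positive}(2)}
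Put $A'=A_\ell(E,T^{-\ell}\omega)$ and $A''=A_\ell(E,\omega)$. Then $A_{-\ell}(E,\omega)=(A')^{-1}$ and $A''A'=A_{2\ell}(E,T^{-\ell}\omega)$. In the frame $U$, the forms $W$ are bounded and non-degenerate, uniformly in $\omega$ and locally uniformly in $E$.

Let $v$ be a unit vector in the fiber over $\omega$, and choose $w$ with $W(v,w)=1$ and $|w|\le C$. Let $\iota_v$ denote contraction with the covector $W(v,\cdot)$. On the exterior algebra,
\[
\mathrm{Id}=w\wedge\iota_v(\cdot)+\iota_v(w\wedge\cdot).
\]
Insert this identity between $A''$ and $A'$. Since the cocycle preserves $W$, every $m$-vector $\zeta$ satisfies
\[
A''A'\zeta=A''\bigl(w\wedge A'\iota_{(A')^{-1}v}\zeta\bigr)+\iota_{A''v}\,A''(w\wedge A'\zeta).
\]
Consequently
\[
\|\wedge^m(A''A')\|\le C\,\|\wedge^mA''\|\,\|\wedge^{m-1}A'\|\,|(A')^{-1}v|+C\,\|\wedge^{m+1}A''\|\,\|\wedge^mA'\|\,|A''v| .
\]
Apply Lemma~\ref{lem:ldt} to $A'$, $A''$ and $A''A'$, with $\epsilon=\gamma_m(E_0)/10$. Outside an event of probability $Ce^{-c\ell}$, which does not depend on $v$, we obtain
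\[
\max_\pm|A_{\pm\ell}v|\ge C^{-1}e^{\ell(\gamma_m(E_0)-4\epsilon)} .
\]
This gives \eqref{eq:hyp} for large $\ell$, with $\gamma=\min\{1,\gamma_m(E_0)/4\}$. Bounded values of $\ell$ are covered by enlarging $C$. \qed

\section{Anderson Localization}

Keep $m$ and $E_0$ as in the previous section. Let $I'$ be a compact interval around $E_0$ on which Theorem~\ref{thm:positive}(2) holds, with $\gamma\le1$. Let $I$ be a compact neighborhood of $E_0$ contained in the interior of $I'$.

Let $u$ be a real solution of $(H_\omega-E)u=0$ with $E\in I'$ and $\|u\|_*<\infty$. Then $u\in\M(E,\omega)$, and the vectors $v_n=\Pi\tau^nu$ satisfy $v_{n+k}=A_k(E,T^n\omega)v_n$. By \eqref{eq:local} and the boundedness of the frame,
\begin{equation}\label{eq:equiv}
C^{-1}|v_n|\le\|u\|_{L^2(|x-n|<1)}+\|\partial_xu\|_{L^2(|x-n|<1)}\le C|v_n|,\qquad|v_n|\le C\langle n\rangle\|u\|_* .
\end{equation}
The first inequality already holds without the term $\partial_xu$. Both parts of Theorem~\ref{thm:general} follow from the next estimate, which is uniform in the energy.

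\begin{proposition}\label{prop:two}
There are $c,C>0$ and events $\mathcal B_n$ with $\PP(\mathcal B_n)\le Ce^{-c|n|}$ such that the following holds. If $\omega\notin\mathcal B_n$ and $E\in I$, then every real solution with $\|u\|_*<\infty$ satisfies
\[
\min\{|v_0|,|v_n|\}\le e^{-c|n|}\|u\|_* .
\]
\end{proposition}

\begin{proof}
We may assume that $|n|$ is large and that $\|u\|_*=1$.

\textbf{1. Local events.} By \eqref{eq:holder} and a telescoping sum, there is an integer $K$ with the following property. If $E,E'\in I'$, $|E-E'|\le e^{-K\ell}$ and $\omega=\omega'$ on $[-K\ell,K\ell]$, then
\[
\|A_{\pm\ell}(E,\omega)-A_{\pm\ell}(E',\omega')\|\le1 .
\]
Call a site $k$ \emph{$(E,\ell)$-good} if some $\omega'\in\Omega$ that agrees with $\omega$ on $[k-K\ell,k+K\ell]$ satisfies \eqref{eq:hyp} at $(E,T^k\omega')$. This condition is closed in $(E,\omega)$. It depends only on the coordinates in that window, and it fails with probability at most $Ce^{-c_0\ell}$, where $c_0$ is the constant from Theorem~\ref{thm:positive}(2).

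Suppose that $k$ is $(E',\ell)$-good, $\ell$ is large, and $|E-E'|\le e^{-K\ell}$. Then our solution at energy $E$ satisfies
\begin{equation}\label{eq:small}
|v_k|\le e^{-\gamma\ell}\max_\pm|v_{k\pm\ell}|\le C(|k|+\ell)e^{-\gamma\ell}.
\end{equation}

\textbf{2. Approximation of $E$ by a finite-volume eigenvalue.} Fix an integer $J\ge(K+1)/c_0$, and put $L=\lfloor|n|/(4KJ)\rfloor$. Take an $e^{-KL}$-net of $I$ with at most $Ce^{KL}$ points. At scale $L$, the sites $3KLi$, $1\le i\le J$, have disjoint windows, and so do their negatives. We exclude the event that, for some point $E'$ of the net, one of these two groups contains no $(E',L)$-good site. By independence, its probability is at most
\[
Ce^{KL}(Ce^{-c_0L})^J\le C'e^{-L}.
\]
By \eqref{eq:small}, there are then sites $k_-<0<k_+$ in the two groups with $|v_{k_\pm}|\le CLe^{-\gamma L}$.

If $|v_0|\le e^{-\gamma L/2}$, we are done. Otherwise, multiply $u$ by a smooth function of $x$ that equals $1$ on $[k_-,k_+]$ and is supported in $(k_--1,k_++1)$. By \eqref{eq:equiv}, the product is an approximate eigenfunction of the Dirichlet restriction of $H_\omega$ to $(k_--1,k_++1)\times Y$, with relative error at most $CLe^{-\gamma L/2}$. Hence this restriction has an eigenvalue $E'\in I'$ with
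\[
|E-E'|\le e^{-\gamma L/3}.
\]

\textbf{3. Elimination of the energy.} There are $J^2$ possible pairs $(k_-,k_+)$. By comparison with the free operator, the corresponding restrictions have at most $CL$ eigenvalues in $I'$ altogether. These eigenvalues are measurable functions of the coordinates $\omega_k$ with $|k|\le3KJL+C$.

Put $\ell=\lfloor\gamma L/(3K)\rfloor$. The window $[n-K\ell,n+K\ell]$ is disjoint from those coordinates. Conditioning on them, we see that outside an event of probability $CLe^{-c_0\ell}$, the site $n$ is $(E',\ell)$-good for each of these eigenvalues $E'$. Since $e^{-\gamma L/3}\le e^{-K\ell}$, estimate \eqref{eq:small} gives $|v_n|\le C|n|e^{-\gamma\ell}$.

Both $L$ and $\ell$ are comparable to $|n|$. The proposition follows, with $\mathcal B_n$ the union of the two excluded events.
\end{proof}

\subsection*{Proof of Theorems~\ref{thm:general} and~\ref{thm:strip}}
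By (H2), there are admissible integers $m_1<m_2<\cdots$. Put $e_0=-\infty$ and $e_i=\mu_*(m_i)/2-1$, so that $e_i\to\infty$, and define
\[
\mathcal E=\bigcup_{i\ge1}\mathcal E_{m_i}\cap(e_{i-1},e_i].
\]
This set has no accumulation points. Every $E_0\notin\mathcal E$ has a neighborhood $I$ on which Proposition~\ref{prop:two} holds for a suitable $m$. Countably many such intervals cover $\R\setminus\mathcal E$.

(1) Fix one of these intervals. By the Borel--Cantelli lemma, almost every $\omega$ lies in only finitely many $\mathcal B_n$. For such $\omega$, let $u\ne0$ be a real solution with $E\in I$ and $\|u\|_*<\infty$. By Theorem~\ref{thm:center}(1), $v_0\ne0$. Proposition~\ref{prop:two} then gives $|v_n|\le e^{-c|n|}\|u\|_*$ for all large $|n|$. By \eqref{eq:equiv}, $u$ is an exponentially decaying eigenfunction. In view of Section~\ref{sec:expansion}, the spectrum in $I$ is pure point, and all eigenfunctions with energy in $I$ decay exponentially.

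It remains to consider the countable set $\mathcal E$. Fix $E\in\mathcal E$, and let $Q_\omega=\mathbf 1_{\{E\}}(H_\omega)$. By Theorem~\ref{thm:center}(1), the rank of $Q_\omega$ is at most $2m$ for a fixed $m$. Therefore
\[
\sum_{n\in\Z}\EE\tr(\chi_nQ_\omega)\le2m .
\]
All terms are equal by stationarity, so they vanish. Hence almost surely $\mathbf 1_{\mathcal E}(H_\omega)=0$. This proves (1).

(2) By stationarity we may take $n'=0$. By compactness, it suffices to bound $\EE\sup_{|\varphi|\le1}\|\chi_n\varphi(H_\omega)\mathbf 1_I(H_\omega)\chi_0\|$ for one interval $I$ as above, the supremum being over Borel functions $\varphi$. On $\mathcal B_n$ the norm is at most $1$. Outside $\mathcal B_n$, let $(u^{(j)})$ be a real orthonormal basis of eigenfunctions for the range of $\mathbf 1_I(H_\omega)$. By Proposition~\ref{prop:two}, \eqref{eq:equiv} and \eqref{eq:HS}, the norm is at most
\[
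\sum_j\|\chi_nu^{(j)}\|\,\|\chi_0u^{(j)}\|\le C\langle n\rangle e^{-c|n|}\sum_j\|u^{(j)}\|_*^2\le C\langle n\rangle e^{-c|n|}.
\]
Taking the expectation and decreasing $c$ proves (2).

This proves Theorem~\ref{thm:general}. Since (H2) and (H3) hold when $Y$ is an interval, Theorem~\ref{thm:strip} follows. \qed

\end{document}
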